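\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\pur}{\mathrm{pur}}
\newcommand{\fin}{\mathrm{fin}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
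\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}
\title{Galois instability of cuspidal cohomology of orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cuspidal cohomology of a Shimura variety need not be stable under the Galois action on \'etale cohomology. We also prove that it is not cut out by algebraic correspondences on any orthogonal Shimura variety over $\bQ$ of even dimension at least six and sufficiently small level. As an application, we show that the rationality of cuspidal cohomology is incompatible with the Hodge conjecture.
\end{abstract}

\section{Introduction}

The cohomology of an arithmetic quotient has a rational structure coming from topology. For a Shimura variety it also has a Galois action. Its cuspidal part is defined analytically, by the vanishing of constant terms, and it is a basic problem whether this part inherits the two structures. In this paper we show that it does not inherit the Galois action in general, and we draw the consequence for the rational structure.

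\subsection{Rational structures}

Let $G$ be a connected reductive group over $\bQ$, and consider the cohomology of its arithmetic quotients with coefficients in an algebraic representation. The rationality problem asks whether the cuspidal subspace is defined over the field of definition of the coefficients.

Clozel gave a positive answer for general linear groups over number fields (\cite{Clozel} Section 3). Franke showed that for these groups the whole decomposition according to parabolic subgroups is rational (\cite{Franke} Theorem 20; see also \cite{FS}). For an arbitrary $G$ the answer is positive when the highest weight of the coefficients is regular, since cuspidal and interior cohomology then agree (see \cite{LS04}).

These results leave open the case of a general group and a singular weight, in particular that of constant coefficients. The difficulty is that a cusp form can have the same Hecke eigenvalues as a residue of an Eisenstein series. Januszewski studied rational structures on spaces of cusp forms and stated conjectures on their Galois conjugates in \cite{Januszewski}. Clozel and Kret followed residual representations under Galois conjugation in \cite{CK}, by means of intersection cohomology and restriction to the boundary.

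\subsection{Galois actions and motives}

On a modular curve, cuspidal cohomology is interior cohomology. It is therefore Galois stable, and it is the realization of a motive (\cite{Deligne}, \cite{Scholl}). For a general Shimura variety, the conjectures of Arthur \cite{Arthur} and Kottwitz \cite{Kottwitz} describe the Galois representations in intersection cohomology through the whole discrete spectrum. They do not say how cusp forms sit inside these representations. One is thus led to the $\ell$-adic and motivic forms of the rationality problem: is cuspidal cohomology Galois stable, and is it cut out by algebraic cycles?

\subsection{Main Results}

Let $V$ be a quadratic space over $\bQ$ of signature $(n,2)$, where $n=2r\geq 6$ is even, and put $G=\SO(V)$. For a compact open subgroup $K\subset G(\bA_\fin)$, let $X_K$ be the Shimura variety of level $K$. It has dimension $n$ and a canonical model over $\bQ$. If $K$ is neat, fix a smooth projective toroidal compactification $\jmath:X_K\hookrightarrow\bar X_K$ over $\bQ$. We write $H^n_\cusp(X_K)\subset H^n(X_K,\bC)$ for the cuspidal cohomology.

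\begin{defn}
Let $W\subset H^n(X_K,\bC)$ be a subspace.
\begin{enumerate}
\item We call $W$ \emph{rational} if it is spanned by elements of $H^n(X_K,\bQ)$.
\item Let $\ell$ be a prime and $\iota:\bC\cong\bar\bQ_\ell$ an isomorphism. We call $W$ \emph{potentially Galois stable} for $\iota$ if $\iota W\subset H^n_{\text{\'et}}(X_{K,\bar\bQ},\bar\bQ_\ell)$ is stable under some open subgroup of $\Gal(\bar\bQ/\bQ)$.
\item For neat $K$, we call $W$ \emph{motivic} if $W=\jmath^*Z_*H^n(\bar X_K,\bC)$ for a $\bC$-linear combination $Z$ of algebraic cycles of codimension $n$ on $(\bar X_K\times\bar X_K)_\bC$.
\end{enumerate}
\end{defn}

Our first two theorems answer the questions of Section 1.2 in the negative.

\begin{mainthm}[Theorem \ref{thm:galois}]\label{A}
Let $L$ be an even unimodular lattice of signature $(n,2)$ with $n\geq 34$. Put $V=L\otimes\bQ$, and let $K$ be any open subgroup of the stabilizer of $L\otimes\hat\bZ$. Then there is no pair $(\ell,\iota)$ for which $H^n_\cusp(X_K)$ is potentially Galois stable.
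\end{mainthm}

\begin{mainthm}[Theorem \ref{thm:motivic}]\label{B}
Let $V$ have signature $(n,2)$ with $n\geq 6$ even. Then $H^n_\cusp(X_K)$ is not motivic for any sufficiently small neat $K$.
\end{mainthm}

For the original rationality problem we obtain the following.

\begin{maincor}[Section 4.3]\label{C}
Let $K$ be neat, and suppose that $H^n_\cusp(X_K)$ is rational.
\begin{enumerate}
\item In the setting of Theorem \ref{B}, the Hodge conjecture is false for $\bar X_K\times\bar X_K$.
\item In the setting of Theorem \ref{A}, there is a Hodge class on $\bar X_K\times\bar X_K$ none of whose $\ell$-adic images is fixed by an open subgroup of $\Gal(\bar\bQ/\bQ)$. In particular, this class is not absolute Hodge.
\end{enumerate}
\end{maincor}

Theorems \ref{A} and \ref{B} are unconditional, and their proofs use neither the trace formula nor the endoscopic classification. For singular cohomology we fall short of an unconditional answer: Corollary \ref{C} shows that cuspidal cohomology is not rational only under the Hodge conjecture, or under the weaker conjecture that Hodge classes are absolute.

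The results come from one phenomenon. A newform $f$ of weight $r+1$ determines a system of Hecke eigenvalues for $G$. Let $P_f$ be its generalized eigenspace in $\jmath^*H^n(\bar X_K,\bC)$, and let $A_f$ be the three-dimensional adjoint Galois representation of $f$.

\begin{mainthm}[Propositions \ref{prop:cuspidal} and \ref{prop:constituents}, Corollary \ref{cor:types}]\label{D}
Suppose that $f$ does not have complex multiplication, and that $K$ is sufficiently small.
\begin{enumerate}
\item Over the discriminant field of $V$, every irreducible constituent of the Tate twist $\iota P_f(r)$ is trivial or isomorphic to $A_f$, and $A_f$ occurs.
\item The space $P_f$ has Hodge types $(n,0)$, $(r,r)$ and $(0,n)$. It contains nonzero cuspidal classes, but none of type $(r,r)$.
\end{enumerate}
\end{mainthm}

Thus cusp forms account for only two of the three Hodge--Tate weights of an irreducible Galois representation. The shape of (1) agrees with the conjectures of Arthur and Kottwitz. We deduce it from the congruence relation by a variant of the arguments of Boston--Lenstra--Ribet \cite{BLR} and Nekov\'a\v r \cite{Nekovar}. For (2), we show that the component at a single prime forces all Fourier coefficients of a cusp form into the negative cone. This belongs to the circle of ideas of Howe \cite{Howe} and Piatetski-Shapiro \cite{PS}; see \cite{LS09} for earlier restrictions on cuspidal cohomology of a similar nature.

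\subsection{Organization of this paper}

Section 2 concerns the Fourier expansion of cusp forms having a degenerate component at one prime, and the resulting constraint at the real place.

Section 3 determines the Hodge types and the Galois constituents of $P_f$.

Section 4 contains the proofs of the main results. The additional ingredient for Theorem \ref{A} is a multiplicity one statement at level one.

\subsection{Notation}

We regard $\bar\bQ$ as a subfield of $\bC$ and write $\Gal_F=\Gal(\bar\bQ/F)$. We fix $\ell$ and $\iota$. Hodge--Tate weights are taken at the place determined by $\iota$, and the cyclotomic character has weight $-1$. Put $\mathbf e(z)=\exp(2\pi iz)$, and let $\psi$ be the character of $\bA/\bQ$ which restricts to $\mathbf e$ on $\bR$. For an algebraic group $H$ over $\bQ$, put $[H]=H(\bQ)\backslash H(\bA)$.

Let $Q$ be the quadratic form of $V$, and set $(x,y)=Q(x+y)-Q(x)-Q(y)$. By Meyer's theorem we can write
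\[V=\bQ e\oplus V_0\oplus\bQ e',\qquad Q(e)=Q(e')=0,\quad (e,e')=1,\]
where $V_0=\langle e,e'\rangle^\perp$ has signature $(n-1,1)$. The stabilizer of $\bQ e$ is a maximal parabolic subgroup $P=MN$ with $M=\GL_1\times\SO(V_0)$. Its unipotent radical $N$ consists of the elements $u_x$ $(x\in V_0)$ given by
\[u_x(\xi e+v+\eta e')=\bigl(\xi-(v,x)-\eta Q(x)\bigr)e+(v+\eta x)+\eta e'.\]
For $T\in V_0$, put $\psi_T(u_x)=\psi((x,T))$, and let $H_T$ be the stabilizer of $T$ in $\SO(V_0)$. Let $C$ be one of the two components of $\{x\in V_0\otimes\bR:Q(x)<0\}$.

We write $G^\circ$ for the identity component of $G(\bR)$, and $K_\infty=\SO(n)\times\SO(2)$ for a maximal compact subgroup of $G^\circ$. A cuspidal representation is an irreducible closed subspace of $L^2_\cusp([G])$. Its smooth vectors are rapidly decreasing functions. If $K$ is not neat, the cohomology of $X_K$ is identified with the $K$-invariants in the cohomology at a neat normal open subgroup.

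\section{Cusp forms with a degenerate component}

The goal of this section is Theorem \ref{thm:noinvariants}, which derives a property of a cuspidal representation at infinity from its component at one prime.

\subsection{Twisted Jacquet modules}

Fix a prime $p$. For a character $\mu$ of $\bQ_p^\times$, let $I(\mu)$ be the normalized induction $\Ind_{P(\bQ_p)}^{G(\bQ_p)}(\mu\boxtimes 1)$.

\begin{defn}
An irreducible smooth representation of $G(\bQ_p)$ is \emph{degenerate} if it is a subquotient of some $I(\mu)$.
\end{defn}

\begin{ex}\label{ex:satake}
Suppose that $V\otimes\bQ_p$ is split and that $\mu$ is unramified. The spherical subquotient of $I(\mu)$ has as its Satake parameter the class in $\SO_{n+2}(\bC)$ with eigenvalues
\[\mu(p),\ 1,\ \mu(p)^{-1},\ p^{r-1},p^{r-2},\ldots,p^{1-r}.\]
Indeed, the last $n-1$ eigenvalues together with one more $1$ form the parameter of the trivial representation of $\SO(V_0)$. The eigenvalues determine the class because $1$ is among them. Hence every spherical representation with a parameter of this form is degenerate.
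\end{ex}

For a smooth representation $\sigma$ of $G(\bQ_p)$, let $J_T(\sigma)$ be the largest quotient on which $N(\bQ_p)$ acts by $\psi_T$. The functor $J_T$ is exact, and $H_T(\bQ_p)$ acts on $J_T(\sigma)$.

\begin{lem}\label{lem:local}
Let $\sigma$ be degenerate, and let $T\in V_0$ be nonzero.
\begin{enumerate}
\item If $Q(T)\neq0$, then $H_T(\bQ_p)$ acts trivially on $J_T(\sigma)$.
\item If $Q(T)=0$, then $U'(\bQ_p)$ acts trivially on $J_T(\sigma)$ for every unipotent algebraic subgroup $U'\subset H_T$.
\end{enumerate}
\end{lem}

\begin{proof}
By exactness it is enough to treat $I(\mu)$. Realize it as a space of homogeneous locally constant functions on the cone of nonzero isotropic vectors $y=\xi e+v+\eta e'$. Let $I_1$ be the subspace of functions vanishing on $\{\eta=0\}$.

Sending $\Phi$ to the function $x\mapsto\Phi(u_xe')$ identifies $I_1$ with $C_c^\infty(V_0\otimes\bQ_p)$. Here $N$ acts by translations and $\SO(V_0)$ acts linearly. Therefore $J_T(I_1)$ is one-dimensional, given by a value of the Fourier transform, and $H_T(\bQ_p)$ acts trivially on it.

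The quotient $I(\mu)/I_1$ consists of homogeneous functions on the vectors $y=\xi e+v$ with $Q(v)=0$. Such a vector is fixed by all $u_x$ with $(x,v)=0$. The character $\psi_T$ is nontrivial on this subgroup unless $T\in\bQ_pv$. By \cite{BZ} Theorem 6.9, an $N$-stable locally closed set of lines on which this exceptional case never occurs contributes nothing to $J_T$.

If $Q(T)\neq0$, it follows that $J_T(I(\mu)/I_1)=0$. This proves (1).

If $Q(T)=0$, it follows that restriction of functions to the plane $\langle e,T\rangle$ does not change $J_T(I(\mu)/I_1)$. The group $H_T$ fixes this plane pointwise. Hence $H_T(\bQ_p)$ acts trivially on both $J_T(I_1)$ and $J_T(I(\mu)/I_1)$. Compact subgroups act semisimply, so they act trivially on $J_T(I(\mu))$. Since $U'(\bQ_p)$ is a union of compact subgroups, we obtain (2).
\end{proof}

\subsection{Support of the Fourier expansion}

Let $\pi$ be a cuspidal representation whose component $\pi_p$ is degenerate. For a smooth vector $\phi\in\pi$ and $T\in V_0$, put
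\[\phi_T(g)=\int_{[N]}\phi(ug)\psi_T(u)^{-1}\,du.\]
For $\gamma\in\SO(V_0)(\bQ)$ we have
\begin{equation}\label{eq:equivariance}
\phi_{\gamma T}(g)=\phi_T(\gamma^{-1}g).
\end{equation}

\begin{lem}\label{lem:invariance}
Let $T\neq0$.
\begin{enumerate}
\item If $Q(T)\neq0$, then $\phi_T$ is left invariant under $H_T(\bQ_p)$.
\item If $U'\subset H_T$ is a vector group over $\bQ$, then $\phi_T$ is left invariant under $U'(\bA)$.
\end{enumerate}
\end{lem}

\begin{proof}
The smooth vectors of $\pi$ form a direct sum of copies of $\pi_p$, and the functional $\phi\mapsto\phi_T(1)$ factors through $J_T$. Apply Lemma \ref{lem:local} to the right translates of $\phi$. This gives (1), and also invariance under $U'(\bQ_p)$. Invariance under $U'(\bQ)$ follows from \eqref{eq:equivariance}. Since $U'(\bQ)U'(\bQ_p)$ is dense in $U'(\bA)$, we get (2).
\end{proof}

\begin{prop}\label{prop:support}
We have $\phi_T=0$ whenever $Q(T)\geq0$.
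\end{prop}

\begin{proof}
For $T=0$ this is cuspidality.

Suppose that $T$ is nonzero and isotropic. Let $U'$ be the unipotent radical of the stabilizer of $\bQ T$ in $\SO(V_0)$. It is a vector group contained in $H_T$. Extend $\psi_T$ to $NU'$, trivially on $U'$. By Lemma \ref{lem:invariance},
\[\phi_T(g)=\int_{[NU']}\phi(ug)\psi_T(u)^{-1}\,du.\]
The unipotent radical of the stabilizer in $G$ of the plane $\langle e,T\rangle$ is
\[\{u_x:(x,T)=0\}\rtimes U'.\]
It is normal in $NU'$, and $\psi_T$ is trivial on it. The integral therefore vanishes by cuspidality.

Suppose that $Q(T)>0$. The orthogonal complement of $T$ in $V_0$ has signature $(n-2,1)$. Its dimension is at least five, so it is isotropic over $\bQ$. Choose in it isotropic vectors $w,w'$ with $(w,w')=1$, and an anisotropic vector $z$ orthogonal to both. Then $H=\SO(\langle w,z,w'\rangle)$ is a split subgroup of $H_T$. By Lemma \ref{lem:invariance}, $\phi_T$ is left invariant under the real points of the two root groups of $H$. They generate the identity component of $H(\bR)$. Thus
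\[\phi_T(g)=\phi_T(\lambda(t)g)\qquad(t>0),\]
where $\lambda(t)\in H(\bR)$ multiplies $w$ by $t$ and $w'$ by $t^{-1}$.

The rational vector $e\wedge w\in\bigwedge^2V$ is fixed by $N$. For an adelic height $\|\cdot\|$ on $\bigwedge^2V$ and $u\in N(\bA)$, we therefore have
\[\|(u\lambda(t)g)^{-1}(e\wedge w)\|=t^{-1}\|g^{-1}(e\wedge w)\|.\]
On the other hand, $\|h^{-1}(e\wedge w)\|$ has a positive lower bound when the image of $h$ stays in a compact subset of $[G]$. Hence $u\lambda(t)g$ leaves every compact subset of $[G]$ as $t\to\infty$, uniformly in $u$. As $\phi$ vanishes at infinity, we conclude that $\phi_T(g)=0$.
\end{proof}

\subsection{The real place}

\begin{thm}\label{thm:noinvariants}
Let $\pi$ be a cuspidal representation of $G(\bA)$ which is degenerate at some prime. Then $\pi$ has no nonzero vector fixed by the factor $\SO(2)$ of $K_\infty$.
\end{thm}

\begin{proof}
Write $R$ for the right regular action. Let $E$ be the spectral measure of $N(\bR)$ on $\pi$, so that $R(u_x)=\int\mathbf e((x,T))\,dE(T)$, the integral being over $V_0\otimes\bR$.

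We first show that $E$ is supported on $\bar C\cup(-\bar C)$. Let $h$ be a Schwartz function on $V_0\otimes\bR$ such that $\hat h(T)=\int h(x)\mathbf e((x,T))\,dx$ is supported in $\{Q>0\}$. For smooth $\phi\in\pi$ and $g\in G(\bA_\fin)$, Proposition \ref{prop:support} gives
\[(R(h)\phi)(g)=\int h(x)\phi(u_xg)\,dx=\sum_{T\in V_0}\hat h(T)\phi_T(g)=0.\]
The function $R(h)\phi$ is continuous, and $G(\bQ)G(\bA_\fin)$ is dense in $G(\bA)$. Hence $R(h)=0$, which proves the assertion on the support.

Choose a nonzero isotropic vector $w\in\bar C$, and write $R(u_{sw})=\exp(2\pi isB)$ with $B$ self-adjoint. By Moore's theorem \cite{Moore}, a vector in the kernel of $B$ is fixed by $G^\circ$. A cusp form fixed by $G^\circ$ is zero, so $B$ is injective. The function $T\mapsto(T,w)$ is nonpositive on $\bar C$ and nonnegative on $-\bar C$. It follows that the projection $E_+$ onto the positive spectral subspace of $B$ equals $E(-\bar C)$.

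We claim that $E_+$ commutes with $G^\circ$. Being $E(-\bar C)$, it commutes with the identity component of $P(\bR)$. Being a function of $B$, it commutes with the centralizer of $\{u_{sw}\}$. Under the identification $\Lie G=\bigwedge^2V$, this subgroup is generated by $e\wedge w$. The element $w\wedge e'$ commutes with $e\wedge w$ and does not lie in $\Lie P$. Since $\Lie P(\bR)$ is a maximal subalgebra, the claim follows.

Now let $\phi\neq0$ be a vector in $E_+\pi$ which is smooth for $G^\circ$, and let $Y$ be the generator of $\{u_{sw}\}$. Then
\[\frac1{2\pi i}\langle dR(\mathrm{Ad}(k)Y)\phi,\phi\rangle
=\langle BR(k)^{-1}\phi,R(k)^{-1}\phi\rangle>0\qquad(k\in K_\infty).\]
The average of $\mathrm{Ad}(k)Y$ over $K_\infty$ is $K_\infty$-invariant, and so lies in $\Lie\SO(2)$. Consequently $\phi$ is not fixed by $\SO(2)$. The same argument, with the opposite sign, applies to $(1-E_+)\pi$. If $\pi$ had a nonzero $\SO(2)$-fixed vector, it would have a smooth one in one of these two subspaces. This completes the proof.
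\end{proof}

\section{The eigenspace attached to a newform}

In this section $K$ is neat. We abbreviate $X=X_K$ and $\bar X=\bar X_K$, and we put
\[H^n_\pur=\jmath^*H^n(\bar X,\bC)\subset H^n(X,\bC).\]
This is the weight $n$ part of the mixed Hodge structure on $H^n(X)$. It is stable under Hecke operators, and $\iota H^n_\pur$ is stable under $\Gal_\bQ$.

\subsection{Hodge types and Hodge--Tate weights}

Let $\mathfrak p^\pm$ be the holomorphic and antiholomorphic tangent spaces at the base point of the symmetric domain. Cuspidal cohomology is the direct sum over $a+b=n$ of the spaces
\begin{equation}\label{eq:cusp}
H^{a,b}_\cusp=\bigoplus_\pi\Hom_{K_\infty}\Bigl(\textstyle\bigwedge^a\mathfrak p^+\otimes\bigwedge^b\mathfrak p^-,\ \pi^K\Bigr).
\end{equation}
Here $\pi$ runs through those summands of a decomposition of $L^2_\cusp([G])$ on which the Casimir operator vanishes (\cite{BW} Chapter II). The elements of \eqref{eq:cusp} are rapidly decreasing harmonic forms of type $(a,b)$, and they inject into $H^n(X,\bC)$ by \cite{Borel}. The following compatibility is well known (cf.\ \cite{Harris}).

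\begin{lem}\label{lem:hodge}
We have $H^{a,b}_\cusp\subset\jmath^*H^{a,b}(\bar X)$.
\end{lem}

\begin{proof}
Let $q_1\cdots q_s=0$ be a local equation of the boundary, and put $\Lambda=\sum_i|\log|q_i||$. By \cite{Mumford} Theorem 3.1 and Proposition 3.4, the members of a frame of the logarithmic cotangent bundle, and of the dual frame, have lengths bounded by powers of $\Lambda$. Hence the coefficients of $\omega\in H^{a,b}_\cusp$ in a logarithmic frame are $O(\Lambda^{-m})$ for every $m$. So $\omega$ is locally integrable on $\bar X$, and the boundary terms in the Stokes formula tend to zero. Thus $\omega$ defines a closed current of type $(a,b)$ on $\bar X$. Its class lies in $H^{a,b}(\bar X)$ and restricts to the class of $\omega$.
\end{proof}

\begin{lem}\label{lem:HT}
Let $W\subset H^n_\pur$ be motivic.
\begin{enumerate}
\item The image of $W$ under a Hecke operator is motivic.
\item The space $W$ is potentially Galois stable, and the multiplicity of $a$ as a Hodge--Tate weight of $\iota W$ is $\dim W^{a,n-a}$.
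\end{enumerate}
\end{lem}

\begin{proof}
A Hecke correspondence $t$ is finite over both factors $X$. Its closure $\bar t$ in $\bar X\times\bar X$ therefore satisfies $\jmath^*\bar t_*=t\jmath^*$. This gives (1).

Write $W=\jmath^*Z_*H^n(\bar X,\bC)$. By specialization we may assume that the components of $Z$ are defined over a number field. Then $\iota W$ is stable under the Galois group of that field. The Hodge--Tate decomposition
\[H^n_{\text{\'et}}(\bar X_{\bar\bQ},\bQ_\ell)\otimes\bC_\ell\cong\bigoplus_aH^{n-a}(\bar X_{\bar\bQ},\Omega^a)\otimes_{\bar\bQ,\iota}\bC_\ell(-a)\]
is compatible with algebraic correspondences (\cite{Faltings}). The kernel of $\jmath^*$ is the image of the Gysin maps of the boundary components, so it is also given by correspondences. Both numbers in (2) are thus the rank of $Z$ on $H^{n-a}(\bar X,\Omega^a)$ modulo these Gysin images, computed over $\bC$ or, through $\iota$, over $\bC_\ell$.
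\end{proof}

\subsection{The cuspidal part}

Let $F=\bQ(\sqrt{(-1)^{r+1}\det V})$ be the discriminant field of $V$. Let $f$ be a newform of weight $r+1$, of any level and character, and let $\alpha_p,\beta_p$ be the roots of its Hecke polynomial at a good prime $p$.

Choose a set $\Sigma$ of primes which contains all but finitely many primes split in $F$. We require that every $p\in\Sigma$ be good for $f$, that $V\otimes\bQ_p$ be split, and that $K=K_pK^p$ with $K_p$ hyperspecial. Let $\bT$ be the tensor product over $p\in\Sigma$ of the complex spherical Hecke algebras. Let $s_p(f)$ be the class in $\SO_{n+2}(\bC)$ with eigenvalues
\begin{equation}\label{eq:satake}
\alpha_p/\beta_p,\ 1,\ \beta_p/\alpha_p,\ p^{r-1},p^{r-2},\ldots,p^{1-r}.
\end{equation}
These classes define a character of $\bT$. We indicate its generalized eigenspace by a subscript $f$, and we put $P_f=(H^n_\pur)_f$.

We quote the existence of the holomorphic theta lift.

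\begin{thm}\label{thm:lift}
\begin{enumerate}
\item If $K$ is sufficiently small, there is a nonzero holomorphic cusp form of weight $n$ and level $K$ whose Satake parameter is $s_p(f)$ at all but finitely many primes $p$ split in $F$.
\item If $V=L\otimes\bQ$ with $L$ even unimodular and $f$ has level one, there is such a form of level one, with parameter $s_p(f)$ at every prime.
\end{enumerate}
\end{thm}

This is the lift from $\SL_2$ of Oda \cite{Oda} and Rallis--Schiffmann \cite{RS}. Its holomorphy in our weight, and its Fourier expansion, which shows that it is cuspidal, are in \cite{Borcherds} Theorem 14.3. It is nonzero for a suitable Schwartz function because $V$ contains two hyperbolic planes, which is the stable range (\cite{Rallis84}). Its Satake parameters are computed in \cite{Rallis82}. For (2), see \cite{Gritsenko} and \cite{Sugano}.

In what follows, ``sufficiently small'' means that $K$ is contained in a level as in Theorem \ref{thm:lift} (1). We then omit the finitely many exceptional primes from $\Sigma$.

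\begin{prop}\label{prop:cuspidal}
We have $(H^{r,r}_\cusp)_f=0$ for every $K$, and $(H^{n,0}_\cusp)_f\neq0$ for sufficiently small $K$.
\end{prop}

\begin{proof}
A cuspidal representation which contributes to the $f$-eigenspace is degenerate at each $p\in\Sigma$, by Example \ref{ex:satake}. The group $\SO(2)$ acts trivially on $\bigwedge^r\mathfrak p^+\otimes\bigwedge^r\mathfrak p^-$. The first assertion now follows from \eqref{eq:cusp} and Theorem \ref{thm:noinvariants}.

The elements of $H^{n,0}_\cusp$ are the holomorphic cusp forms of weight $n$. The second assertion is therefore Theorem \ref{thm:lift}.
\end{proof}

\subsection{The Galois constituents}

From now on assume that $f$ does not have complex multiplication. Such newforms exist in every weight at least two. Let $A_f$ be the representation of $\Gal_\bQ$ on the trace zero endomorphisms of Deligne's representation \cite{Deligne} attached to $f$ and $\iota$. At a good prime $p\neq\ell$, Frobenius acts on $A_f$ with eigenvalues $\alpha_p/\beta_p,1,\beta_p/\alpha_p$; we suppress $\iota$ from the notation. The Hodge--Tate weights of $A_f$ are $-r,0,r$. By \cite{Ribet}, the image of every open subgroup of $\Gal_\bQ$ is Zariski dense in $\SO_3$. In particular, $A_f$ stays irreducible on open subgroups.

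We use the congruence relation of Blasius and Rogawski \cite{BR} in the following form.

\begin{thm}\label{thm:congruence}
For all but finitely many $p\in\Sigma$, geometric Frobenius at $p$ acting on $H^n_c(X_{\bar\bQ},\bar\bQ_\ell)$ is annihilated by the polynomial with Hecke operator coefficients whose Satake transform is $\det(x-p^rs)$. Here $s\in\SO_{n+2}$ acts by the standard representation.
\end{thm}

For Shimura varieties of Hodge type, in particular for $\GSpin(V)$, the congruence relation is \cite{Wu} Corollary 1.2; see also \cite{Li} and \cite{Lee}. The variety $X$ is finitely covered over $\bQ$ by a Shimura variety for $\GSpin(V)$. Pullback to this cover is injective and Hecke equivariant, and the representation of the dual group attached to the Shimura cocharacter restricts to the standard representation of $\SO_{n+2}$. This gives the statement above.

\begin{lem}\label{lem:BLR}
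Let $\sigma$ be an irreducible continuous representation of $\Gal_F$ on a finite-dimensional $\bar\bQ_\ell$-vector space. Suppose that, for $g$ in a dense subset of $\Gal_F$, every eigenvalue of $\sigma(g)$ is an eigenvalue of $A_f(g)$. Then $\sigma$ is trivial or isomorphic to $A_f$.
\end{lem}

\begin{proof}
Let $d=\dim\sigma$, and let $\mathcal G\subset\SO_3\times\GL_d$ be the Zariski closure of the image of $A_f\oplus\sigma$. Write $\chi_a$ for the characteristic polynomial of $a\in\SO_3$. The equation $\chi_a(b)^d=0$ is Zariski closed, so it holds for all $(a,b)\in\mathcal G$.

The projection $\mathcal G\to\SO_3$ is surjective. By the equation, its kernel acts on $\sigma$ by unipotent matrices. The fixed space of this normal subgroup is nonzero and $\mathcal G$-stable, so the kernel acts trivially. Thus $\sigma$ comes from an irreducible algebraic representation of $\SO_3$. The equation shows that its weights lie in $\{-1,0,1\}$. It is therefore trivial or standard.
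\end{proof}

\begin{prop}\label{prop:constituents}
Every irreducible constituent of $\iota P_f(r)$, as a representation of $\Gal_F$, is trivial or isomorphic to $A_f$.
\end{prop}

\begin{proof}
The multiset \eqref{eq:satake} is stable under inversion. Theorem \ref{thm:congruence} and Poincar\'e duality therefore show that, for almost all $p\in\Sigma$, the eigenvalues of Frobenius on $\iota P_f(r)$ are among the numbers \eqref{eq:satake}.

Since $P_f$ is a subquotient of $H^n(\bar X)$, these eigenvalues have absolute value one for almost all $p$, by Deligne's purity theorem. This excludes $p^j$ for $j\neq0$. The Frobenius elements of the primes of $F$ above $\Sigma$ are dense in $\Gal_F$ by the Chebotarev theorem. Now apply Lemma \ref{lem:BLR}.
\end{proof}

\begin{cor}\label{cor:types}
The Hodge types of $P_f$ are among $(n,0)$, $(r,r)$ and $(0,n)$. If $K$ is sufficiently small, then all three occur, and $A_f$ is a constituent of $\iota P_f(r)$.
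\end{cor}

\begin{proof}
The space $P_f$ is the image of $H^n_\pur$ under an element of $\bT$, so it is motivic by Lemma \ref{lem:HT} (1). By Proposition \ref{prop:constituents}, its Hodge--Tate weights are among $0,r,n$. Lemma \ref{lem:HT} (2) gives the first assertion.

For small $K$, the type $(n,0)$ occurs by Lemma \ref{lem:hodge} and Proposition \ref{prop:cuspidal}. Hence some constituent of $\iota P_f(r)$ is nontrivial. It is $A_f$, which contributes all three weights.
\end{proof}

\section{Proofs of the main results}

\subsection{General quadratic spaces}

\begin{thm}\label{thm:motivic}
If $K$ is neat and sufficiently small, then $H^n_\cusp(X_K)$ is not motivic.
\end{thm}

\begin{proof}
Fix a newform $f$ of weight $r+1$ without complex multiplication, and take $K$ sufficiently small for $f$. Put $W=H^n_\cusp(X_K)_f$. By Lemma \ref{lem:hodge} and Proposition \ref{prop:cuspidal}, $W$ is a nonzero subspace of $P_f$, it is the sum of its Hodge components, and $W^{r,r}=0$.

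Suppose that $H^n_\cusp(X_K)$ is motivic. Then so is $W$, by Lemma \ref{lem:HT} (1). Hence $\iota W(r)$ is a nonzero representation of an open subgroup of $\Gal_F$. Its constituents are trivial or isomorphic to $A_f$, by Proposition \ref{prop:constituents}. Both of these have $0$ as a Hodge--Tate weight. Lemma \ref{lem:HT} (2) then gives $W^{r,r}\neq0$, a contradiction.
\end{proof}

\subsection{Even unimodular lattices}

For an arbitrary $\iota$, a Galois stable subspace need not have Hodge--Tate weights matching its Hodge types. To prove Theorem \ref{A} we shall use instead the dimension of the cuspidal eigenspace and the action of complex conjugation.

Let $L$ be even unimodular of signature $(n,2)$ with $n\geq34$. Then $n\equiv2\pmod 8$ and $F=\bQ$. The weight $k=r+1$ is even and at least $18$, so $S_k(\SL_2(\bZ))\neq0$. Forms of level one do not have complex multiplication.

Write $L=\bZ e\oplus L_0\oplus\bZ e'$, where $L_0$ is the orthogonal sum of a hyperbolic plane and a positive definite even unimodular lattice $L_1$ of rank $n-2$. Let $K_L$ be the stabilizer of $L\otimes\hat\bZ$. At level $K_L$ we take $\Sigma$ to be the set of all primes.

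The lattice $L$ is unique in its genus, and its orthogonal group meets all four components of $\mathrm O(n,2)$. Hence $X_{K_L}$ is the quotient of the tube domain $V_0\otimes\bR-iC$ by $\SO(L)\cap G^\circ$. A holomorphic cusp form $\Phi$ of weight $n$ on it has an expansion
\[\Phi(Z)=\sum_{T\in L_0\cap C}c(T)\mathbf e((T,Z)).\]
Write $T=(l,\lambda,m)$ with $l,m\geq1$, $\lambda\in L_1$ and $Q(T)=Q(\lambda)-lm$. For fixed $m$, the series
\[\Phi_m(\tau,z)=\sum_{l,\lambda}c(l,\lambda,m)\mathbf e(l\tau+(\lambda,z))\]
is a Jacobi cusp form of weight $n$ and index $m$ for $L_1$ (see \cite{Gritsenko}).

The next lemma follows an argument of Zagier \cite{Zagier}.

\begin{lem}\label{lem:primitive}
If $\Phi\neq0$, then $c(T)\neq0$ for some primitive $T\in L_0$.
\end{lem}

\begin{proof}
Choose $m$ with $\Phi_m\neq0$. Let $d$ be the lowest degree occurring in the Taylor expansion of $\Phi_m$ at $z=0$. Evaluating the term of degree $d$ at a suitable $z$, we obtain a nonzero cusp form of weight $n+d$ for $\SL_2(\bZ)$. By \cite{AL} Theorem 1, its $l$th coefficient is nonzero for some $l$ prime to $m$. Then $c(l,\lambda,m)\neq0$ for some $\lambda$, and $(l,\lambda,m)$ is primitive.
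\end{proof}

\begin{lem}\label{lem:genus}
Suppose that $\Phi\in H^{n,0}_\cusp(X_{K_L})_f$ for a newform $f$ of level one. If $T,T'\in L_0\cap C$ are primitive and $Q(T)=Q(T')$, then $c(T)=c(T')$.
\end{lem}

\begin{proof}
Let $\phi$ be the adelic form attached to $\Phi$. It is a sum of vectors in cuspidal representations which are degenerate at every prime. By Lemma \ref{lem:invariance} (1) and right $K_L$-invariance,
\[\phi_T(gh)=\phi_T(g)\qquad(g\in G^\circ,\ h\in H_T(\bA_\fin)).\]

By Witt's theorem there is $\gamma\in\SO(V_0)(\bQ)$ with $\gamma T=T'$. It preserves $C$, so its real component $\gamma_\infty$ lies in $G^\circ$. Each $L_0\otimes\bZ_p$ is a sum of at least two hyperbolic planes. By Eichler's criterion there is therefore $\kappa\in\SO(L_0\otimes\hat\bZ)$ with $\kappa T=T'$. Then $\gamma_\fin^{-1}\kappa\in H_T(\bA_\fin)$, and \eqref{eq:equivariance} gives
\[\phi_{T'}(g)=\phi_T(\gamma_\infty^{-1}g\cdot\gamma_\fin^{-1}\kappa)=\phi_T(\gamma_\infty^{-1}g)\qquad(g\in G^\circ).\]
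The element $\gamma_\infty$ acts linearly on the tube domain, with factor of automorphy one. The last identity thus reads $c(T')\mathbf e((T',Z))=c(T)\mathbf e((T,\gamma^{-1}Z))$, and the assertion follows.
\end{proof}

\begin{prop}\label{prop:multone}
For every newform $f$ of level one and weight $k$, the space $H^n_\cusp(X_{K_L})_f$ has dimension two, with Hodge types $(n,0)$ and $(0,n)$.
\end{prop}

\begin{proof}
Distinct newforms of level one give distinct characters of $\bT$. Indeed, if the adjoint Satake parameters of two of them agree, then one is a twist of the other (\cite{Ramakrishnan} Theorem 4.1.2). The twisting character is unramified at all primes, hence trivial.

Let $\mathcal S$ be the direct sum of the spaces $H^{n,0}_\cusp(X_{K_L})_f$ over all these newforms. Since $L_1$ is even unimodular, $\Phi_1$ is the product of the Jacobi theta series of $L_1$ and the form
\[g_\Phi(\tau)=\sum_{l\geq1}c(l,0,1)\mathbf e(l\tau)\in S_k(\SL_2(\bZ)).\]
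The weight is $n-(n-2)/2=k$. For $\Phi\in\mathcal S$ and primitive $T$, Lemma \ref{lem:genus} gives $c(T)=c(-Q(T),0,1)$. By Lemma \ref{lem:primitive}, the map $\Phi\mapsto g_\Phi$ is therefore injective on $\mathcal S$. The space $\mathcal S$ has $\dim S_k(\SL_2(\bZ))$ summands, and each is nonzero by Theorem \ref{thm:lift} (2). So each summand has dimension one.

The Hecke eigenvalues are real, so the component of type $(0,n)$ is the complex conjugate of that of type $(n,0)$. To exclude the other types, pass to a neat normal open subgroup of $K_L$, and remove finitely many primes from $\Sigma$. Lemma \ref{lem:hodge} and Corollary \ref{cor:types} leave only the type $(r,r)$, which is excluded by Proposition \ref{prop:cuspidal}.
\end{proof}

\begin{thm}\label{thm:galois}
Let $K\subset K_L$ be an open subgroup. Then $H^n_\cusp(X_K)$ is not potentially Galois stable for $\iota$.
\end{thm}

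\begin{proof}
Suppose that it is. Fix a newform $f$ of level one and weight $k$, and put $W=H^n_\cusp(X_{K_L})_f$. This is the intersection of $H^n_\cusp(X_K)$ with the Galois stable subspace $H^n(X_{K_L},\bC)_f$. Hence $\iota W$ is stable under an open subgroup $\Delta\subset\Gal_\bQ$, which we may take to be normal.

Form $P_f$ at a neat level contained in $K_L$, so that $W\subset P_f$. The $\Delta$-constituents of $\iota P_f(r)$ are trivial or isomorphic to $A_f$, by Proposition \ref{prop:constituents}. Since $\dim W=2$ by Proposition \ref{prop:multone}, all the $\Delta$-constituents of $\iota W(r)$ are trivial.

Let $U\subset\iota P_f(r)$ be the largest $\Delta$-subrepresentation with only trivial constituents. It contains $\iota W(r)$, and it is stable under $\Gal_\bQ$ because $\Delta$ is normal. As $F=\bQ$, Proposition \ref{prop:constituents} applies to $\Gal_\bQ$ itself. The constituent $A_f$ cannot occur in $U$, so $\Gal_\bQ$ acts unipotently on $U$. In particular, complex conjugation acts on $U$ as the identity.

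Under the comparison isomorphism, complex conjugation acts on $\iota P_f(r)$ as $(-1)^rF_\infty$, where $F_\infty$ is induced by the conjugation of complex points. Thus $F_\infty$ is a scalar on $W$. But $F_\infty$ sends classes of type $(n,0)$ to classes of type $(0,n)$, and $W^{n,0}\neq0$. This is a contradiction.
\end{proof}

\begin{ex}
For $n=34$, the only newform of level one and weight $18$ is the product of the discriminant and the Eisenstein series of weight six. The cuspidal part of its eigenspace in $H^{34}(\SO(L)\cap G^\circ,\bC)$ is spanned by one holomorphic form of top degree and its conjugate.
\end{ex}

\begin{rem}
Hecke operators, products with algebraic classes, and the natural maps from compactly supported and intersection cohomology all commute with an open subgroup of the Galois group. Theorem \ref{thm:galois} shows that cuspidal cohomology cannot in general be characterized by kernels and images of these operations.
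\end{rem}

\subsection{Application to rational structures}

\begin{proof}[Proof of Corollary \ref{C}]
Suppose that $H^n_\cusp(X_K)=W_\bQ\otimes\bC$ with $W_\bQ\subset H^n(X_K,\bQ)$. By Lemma \ref{lem:hodge}, $W_\bQ$ is a Hodge substructure of $\jmath^*H^n(\bar X_K,\bQ)$. Its preimage is a Hodge substructure of $H^n(\bar X_K,\bQ)$. Polarizable Hodge structures are semisimple, so this preimage is the image of an idempotent endomorphism $\zeta$ of the Hodge structure. Regard $\zeta$ as a Hodge class in $H^{2n}(\bar X_K\times\bar X_K,\bQ)(n)$.

If $\zeta$ is algebraic, then $H^n_\cusp(X_K)$ is motivic, contrary to Theorem \ref{thm:motivic}. This proves (1).

If an $\ell$-adic image of $\zeta$ is fixed by an open subgroup of $\Gal_\bQ$, then $W_\bQ\otimes\bQ_\ell$ is stable under that subgroup, contrary to Theorem \ref{thm:galois}. The $\ell$-adic components of an absolute Hodge class are fixed by an open subgroup (\cite{DMOS} Proposition 2.9). This proves (2).
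\end{proof}

\begin{rem}
Our results concern the position of the cuspidal subspace inside the cohomology. They do not contradict the expectation that the Galois conjugates of the finite part of a cuspidal cohomological representation are again finite parts of such representations. That is a statement about isomorphism classes, and the eigensystems used here are permuted along with the newforms $f$.
\end{rem}

\end{document}
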